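\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\title[Hyperbolic or semi-parabolic H\'enon maps]{Complex H\'enon maps with a dominated splitting are either hyperbolic or semi-parabolic}
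\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complex H\'enon map with a dominated splitting on its Julia set is hyperbolic, unless some periodic point has a root of unity as a multiplier. More precisely, if such a map is dissipative, then it has finitely many Fatou components, those with bounded orbits are attracting or semi-parabolic, and the saddles are dense in the Julia set. Lyubich and Peters obtained these conclusions for maps of degree $d$ whose Jacobian has modulus less than $d^{-2}$; we remove this restriction. The proof carries over to invertible maps a method for post-critically finite endomorphisms. We introduce a substitute for the post-critical set, construct bounded inverse branches in its complement, and show that it contains the boundary of every rotation domain. We then prove that it meets the Julia set in finitely many points. As an application, a dissipative H\'enon map without semi-parabolic points is hyperbolic as soon as its forward Julia set is a lamination.
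\end{abstract}

\keywords{Complex H\'enon maps, dominated splitting, hyperbolicity, wandering domains, rotation domains}
\subjclass[2020]{Primary 37F80, 37D30; Secondary 32H50, 37F15}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f\colon\CC^2\to\CC^2$ be a \emph{H\'enon map}, that is, a polynomial automorphism of dynamical degree $d\geq2$. Its Jacobian determinant is a constant $b$, and $f$ is \emph{dissipative} if $|b|<1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit, and set $J^\pm:=\partial K^\pm$. The \emph{Julia set} is $J:=J^+\cap J^-$. It contains the closure $J^*$ of the set of saddle periodic points. A \emph{dominated splitting} on $J$ is a continuous invariant decomposition $\CC^2=E^s_x\oplus E^c_x$, $x\in J$, into complex lines, such that
\[
\|D_xf^n|_{E^s}\|\leq C\theta^n\,\|D_xf^n|_{E^c}\|\qquad(x\in J,\ n\geq0)
\]
for some $C>0$ and $\theta<1$. The map $f$ is \emph{hyperbolic} if there is such a splitting with $E^s$ uniformly contracted and $E^c$ uniformly expanded. A periodic point of a dissipative map is \emph{semi-parabolic} if one of its multipliers is a root of unity.

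A dominated splitting is the counterpart, for an invertible map, of the absence of critical points on the Julia set. A polynomial in one variable without critical points on its Julia set is hyperbolic or has a parabolic cycle. Lyubich and Peters \cite{LP21} proved the corresponding theorem for H\'enon maps which are \emph{substantially dissipative}, meaning that $|b|<d^{-2}$. To our knowledge the range $d^{-2}\leq|b|<1$ has remained open. We settle it here.

\begin{mainthm}
Let $f$ be a dissipative H\'enon map with a dominated splitting on $J$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The interior of $K^+$ has finitely many components. On each of them, the iterates of some power of $f$ converge to a sink or to a semi-parabolic point.
\item The periodic points in $J$ are saddles, except for finitely many semi-parabolic points. Moreover $\|D_xf^{-n}|_{E^c}\|\to0$ uniformly on every compact subset of $J$ which contains no semi-parabolic point.
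\item We have $J=J^*$.
\end{enumerate}
\end{mainthm}

\begin{corollary}\label{cor:hyperbolic}
A H\'enon map, with arbitrary Jacobian, is hyperbolic if and only if it has a dominated splitting on $J$ and no periodic point in $J$ has a root of unity as a multiplier.
\end{corollary}

The passage from domination to hyperbolicity goes back to Pujals and Sambarino \cite{PS00}, who treated $C^2$ diffeomorphisms of real surfaces. In their setting the centre direction has real dimension one. Here it has real dimension two, and one has to rule out Cremer points, Siegel discs, Herman rings and wandering domains. Some hypothesis is needed for this: dissipative H\'enon maps may have Siegel discs, infinitely many sinks \cite{Buz97} and wandering domains \cite{BB23}. Semi-parabolic maps of small Jacobian were described by Radu and Tanase \cite{RT19}. For hyperbolic maps, assertions (1) and (3) are due to Bedford and Smillie \cite{BS91a}. Other criteria for hyperbolicity were found by Dujardin \cite{Duj20} and by Bedford and Dujardin \cite{BD22}.

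\subsection*{A post-critical set}
We follow the plan by which Le \cite{Le26} excludes neutral multipliers for post-critically finite endomorphisms of $\PP^N$. There, the Green function bounds the inverse branches outside the post-critical set, and forces their limits into its zero level. Almost every boundary value of a maximal rotation disc then lies in the post-critical set. As this set is algebraic, a boundary uniqueness theorem shows that the disc cannot exist.

A H\'enon map has no critical points. We replace them by a large compact subset $Q$ of $\Int K^+$, on which the splitting gives no information, and we set
\[
P(Q):=\overline{\textstyle\bigcup_{n\geq0}f^n(Q)}.
\]
By a \emph{rotation domain} we mean a Siegel disc or a Herman ring $\Sigma$, as in Theorem~\ref{thm:recurrent}.

\begin{thmA}
Let $f$ be as in the Main Theorem. There is a compact set $Q\subset\Int K^+$, possibly empty, with the following properties.
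\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every sink lies in $P(Q)$, and $\|D_xf^{-n}|_{E^c}\|\to0$ uniformly on compact subsets of $J\setminus P(Q)$.
\item For every rotation domain $\Sigma$, we have $\overline\Sigma\setminus\Sigma\subset P(Q)\cap J$.
\end{enumerate}
\end{thmA}

\subsection*{Finiteness}
In \cite{Le26} the post-critical set is small by assumption. In our situation this has to be proved, and the obstacle is that $Q$ might meet a wandering component.

\begin{thmB}
Let $f$ be as in the Main Theorem. Every component of $\Int K^+$ is periodic. For every compact set $Q\subset\Int K^+$, the set $P(Q)\cap J^+$ is finite and consists of semi-parabolic points.
\end{thmB}

Our last result replaces the splitting by a geometric condition on $J^+$ alone.

\begin{thmC}
Let $f$ be a dissipative H\'enon map such that, in a neighbourhood of $J$, the set $J^+$ is a lamination by Riemann surfaces. Then the conclusions of the Main Theorem hold. In particular, $f$ is hyperbolic or has a semi-parabolic point.
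\end{thmC}

\subsection*{Relation with earlier work}
The conclusions of the Main Theorem are modelled on those of \cite{LP21}. The inequality $|b|<d^{-2}$, which is also assumed in \cite{LP14,DL15}, makes Wiman's theorem on subharmonic functions of order less than $1/2$ available on stable manifolds, and so controls their global geometry. Lyubich and Peters combine it with degree estimates in the manner of Carleson, Jones and Yoccoz \cite{CJY94}. We need neither tool. The cone fields and stable discs of Section~\ref{sec:prelim} are standard, and are used in \cite{LP21} as well.

The use of bounded inverse branches, and the exclusion of rotation domains through their boundaries, are taken from \cite{Le26}. That paper develops ideas of Ueda \cite{Ued98}; see also Sun and Zhao \cite{SZ26}. Two further arguments are needed here.

The first constructs the inverse branches, for which no covering map is available. They take values in small linear discs, and an induction based on Koebe's quarter theorem keeps them there (Proposition~\ref{prop:derivative}).

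The second treats wandering components. We look only at the times when the orbit of $Q$ comes closer to $J^+$ than ever before, for a weighted distance. At these times univalent inverse branches suffice. A related comparison between the distance to the post-singular set and the distance to the boundary of a wandering domain is used in transcendental dynamics \cite{BFJK20}.

\subsection*{Organization}
Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:bib} constructs the inverse branches, and Section~\ref{sec:rotation} proves Theorem~A. Theorem~B is proved in Section~\ref{sec:finite} and the Main Theorem in Section~\ref{sec:main}. Section~\ref{sec:consequences} contains Corollary~\ref{cor:hyperbolic} and Theorem~C, and Section~\ref{sec:questions} two questions.

\section{Preliminaries}\label{sec:prelim}

We write $D(0,r)$ for the disc of radius $r$ about $0$ in $\CC$, and $\DD:=D(0,1)$. Norms and distances are Euclidean. A \emph{component} always means a connected component of $\Int K^+$. Its boundary lies in $J^+$. As $f$ permutes the components, each of them is periodic or wandering. Until Section~\ref{sec:consequences}, $f$ is dissipative.

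\subsection{Green functions and Fatou components}
We use the following facts from \cite{FM89,BS91a,BS91b}.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item There are continuous functions $G^\pm\geq0$ on $\CC^2$, with zero sets $K^\pm$ and pluriharmonic outside them, such that $G^+\circ f=d\,G^+$ and $G^-\circ f=d^{-1}G^-$. The function $\max(G^+,G^-)$ is proper.
\item The set $K^-$ has empty interior. Hence $J=J^+\cap K^-$.
\item Every iterate of $f$ has finitely many fixed points. Saddles exist, and every saddle $p$ satisfies $\overline{W^s(p)}=J^+$ and $\overline{W^u(p)}=J^-$.
\end{enumerate}
By (H1), the maps $f^n$, $n\geq0$, are uniformly bounded on each compact subset of $K^+$, and their limit values there lie in $K^+\cap K^-$. The same holds for $f^{-n}$ on $K^-$.

A component $\Omega$ of period $m$ is \emph{recurrent} if some $f^m$-orbit in $\Omega$ has an accumulation point in $\Omega$.

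\begin{theorem}[Bedford--Smillie \cite{BS91b}; see also \cite{FS95}]\label{thm:recurrent}
A recurrent component $\Omega$ of period $m$ is either the basin of an attracting fixed point of $f^m$, or the basin of a rotation domain. The latter means the following. There are a disc or annulus $\mathcal A$, centred at $0$ and of outer radius $1$, and a proper holomorphic embedding $\varphi\colon\mathcal A\to\Omega$, such that $f^m(\varphi(\zeta))=\varphi(\lambda\zeta)$ with $|\lambda|=1$. Every $f^m$-orbit in $\Omega$ is asymptotic to an orbit in $\Sigma:=\varphi(\mathcal A)$.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $q$ be a fixed point of a local biholomorphism of $\CC^2$, with multipliers $|\mu|<1=|\lambda|$. Consider an orbit which converges to $q$ and does not lie on the strong stable curve of $q$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup(Lyubich--Radu--Tanase \cite{LRT20}\textup) If such an orbit exists, then $\lambda$ is a root of unity.
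\item \textup(Ueda \cite{Ued86}, Hakim \cite{Hak94}\textup) Assume that $\lambda=1$ and that $q$ is an isolated fixed point. There are finitely many connected, forward invariant open sets, the \emph{petals}, on which the iterates converge to $q$, and every such orbit enters one of them.
\end{enumerate}
\end{theorem}

Part (1) rests on the conjugacy of \cite{LRT20} between the map on a centre manifold and a holomorphic germ in one variable, to which a theorem of P\'erez-Marco \cite{PM95} applies. By (H3), part (2) applies to a suitable iterate of $f$ at every semi-parabolic point.

\subsection{Discs with bounded orbit}

\begin{lemma}\label{lem:vitali}
Let $p$ be a saddle. If $h\colon\DD\to K^+$ is holomorphic and $h(0)\in W^s(p)$, then $h$ is a holomorphic map into the immersed curve $W^s(p)$. The same holds with $K^-$ and $W^u(p)$.
\end{lemma}

\begin{proof}
We may assume that $p$ is fixed. The family $(f^n\circ h)$ is locally bounded, hence equicontinuous at $0$. So for $\zeta$ near $0$, the orbit of $h(\zeta)$ eventually stays in a small neighbourhood of $p$, and therefore converges to $p$. By Vitali's theorem, $f^n\circ h\to p$ locally uniformly on $\DD$. Thus, for large $n$, the map $f^n\circ h$ sends a given compact subset of $\DD$ into the local stable manifold of $p$.
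\end{proof}

\begin{lemma}\label{lem:family}
Let $Y$ be a relatively open subset of $J^+$. Let $\gamma_x\colon\DD\to K^+$, $x\in Y$, be holomorphic embeddings which depend continuously on $x$, with $\gamma_x(0)=x$. Then $\gamma_x(\DD)\subset J^+$ for every $x\in Y$, and no holomorphic disc transverse to $\gamma_x$ at $x$ is contained in $K^+$.
\end{lemma}

\begin{proof}
Fix a saddle $p$. By (H3), $x$ is a limit of points $x_j\in Y\cap W^s(p)$. By Lemma~\ref{lem:vitali}, $\gamma_{x_j}(\DD)\subset W^s(p)\subset J^+$, which gives the first assertion. A disc transverse to $\gamma_x$ at $x$ meets $\gamma_{x_j}$ transversally for large $j$. By the inclination lemma, the forward images of its tangent vector at the intersection point are unbounded. If the disc were contained in $K^+$, they would be bounded by the Cauchy estimates.
\end{proof}

\subsection{Cones and stable discs}\label{ssec:cones}
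From here to the end of Section~\ref{sec:main}, $f$ has a dominated splitting on $J$. The product $\|Df^n|_{E^s}\|\,\|Df^n|_{E^c}\|$ is comparable to $|b|^n$, so $E^s$ is uniformly contracted. Extend the splitting continuously to a compact neighbourhood $N$ of $J$. For $z\in N$, write $w=w^s+w^c$ accordingly, and define the \emph{horizontal cones}
\[
H_\alpha(z):=\{w\in\CC^2:|w^s|\leq\alpha|w^c|\}.
\]
There is $C_0\geq1$ with $|w^s|,|w^c|\leq C_0|w|$.

Theorems A and B and the Main Theorem hold for $f$ if they hold for an iterate of $f$. We replace $f$ by an iterate, whose degree we still call $d$, and shrink $N$, so that for $z\in N\cap f^{-1}(N)$,
\begin{gather}
D_zf\bigl(H_3(z)\bigr)\subset H_{1/2}(f(z)),\label{eq:cone}\\
|D_zf(w)|\leq\tfrac12|w|\quad\text{whenever }D_zf(w)\notin H_{1/2}(f(z)).\label{eq:vertical}
\end{gather}
There is $C_1\geq1$ such that, if $n\geq1$ and $z,f(z),\dots,f^n(z)\in N$, then
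\begin{equation}\label{eq:norm}
\|D_zf^n\|\,|w|\leq C_1|D_zf^n(w)|\qquad(w\in H_1(z)).
\end{equation}
Indeed, by \eqref{eq:cone} the linear map $\ell(w):=(D_zf^n(w))^c$ does not vanish on $H_3(z)\setminus\{0\}$, so $\|\ell|_{E^s}\|\leq\frac13\|\ell|_{E^c}\|$. On $H_1(z)$, the three quantities $|D_zf^n(w)|$, $|\ell(w)|$ and $\|\ell|_{E^c}\|\,|w|$ are therefore uniformly comparable. Finally, $H_1(z)$ contains two unit vectors whose angle is bounded below.

Let $\Lambda$ be the compact set of points whose forward orbit stays in $N$. If $N$ is small enough, the strong stable manifold theorem \cite{HPS77} provides holomorphic embeddings $\gamma_x\colon\DD\to\CC^2$, depending continuously on $x\in\Lambda$, with
\[
\gamma_x(0)=x,\qquad\gamma_x'(0)\notin H_3(x)\qquad\text{and}\qquad\diam f^n(\gamma_x(\DD))\to0.
\]
In particular $\gamma_x(\DD)\subset K^+$.

By (H1) and (H2), the compact sets $J^+\cap\{G^-\leq\eta\}$ decrease to $J$ as $\eta\to0$. Fix $s>0$ such that $J^+\cap\{G^-\leq ds\}\subset\Int N$, and set
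\[
Y:=J^+\cap\{G^-<ds\}.
\]
As $f(Y)\subset Y$, we have $Y\subset\Lambda$. Lemma~\ref{lem:family} gives the following.

\begin{corollary}\label{cor:transverse}
Let $x\in Y$. Then $\gamma_x(\DD)\subset J^+$, and no holomorphic disc through $x$ with a nonzero tangent vector in $H_1(x)$ is contained in $K^+$.
\end{corollary}

For $y\in N$, choose a unit vector $e_y\in E^c_y$. A \emph{horizontal graph} of radius $R$ at $y$ is a map $\psi(\zeta)=y+\zeta e_y+\sigma(\zeta)$ on $D(0,R)$, where $\sigma$ is holomorphic with values in $E^s_y$, $\sigma(0)=0$ and $|\sigma'|\leq1$. Such a map is $2$-Lipschitz.

\begin{lemma}\label{lem:crossing}
There are $L_0\geq1$ and $r_0>0$ with the following property. Let $x\in\Lambda$, $y\in N$ and $0<r\leq r_0$, with $|x-y|\leq r$. Then every horizontal graph of radius $L_0r$ at $y$ meets $\gamma_x$ transversally.
\end{lemma}

\begin{proof}
Use the affine coordinates $(\zeta,v)\mapsto y+\zeta e_y+v$, with $v\in E^s_y$. Both coordinates of $x$ have norm at most $C_0r$. By continuity and compactness, if $r_0$ is small, then a piece of $\gamma_x(\DD)$ through $x$ is a graph $\zeta=k(v)$ over $\{|v|\leq4C_0r_0\}$, where $k$ is $\frac12$-Lipschitz. For $|\zeta|\leq3C_0r$ we have
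\[
|k(\sigma(\zeta))|\leq C_0r+\tfrac12(|\zeta|+C_0r)\leq3C_0r.
\]
So the contraction $k\circ\sigma$ has a fixed point, which is a transverse intersection. Take $L_0:=4C_0$.
\end{proof}

\section{Bounded inverse branches}\label{sec:bib}

\subsection{The post-critical set}\label{ssec:Q}
Let $X$ be the compact set $\{G^-\leq s,\ G^+\leq1\}$. Fix $a>0$ such that:
\begin{enumerate}[label=\textup{(a\arabic*)}]
\item the closed $2a$-neighbourhood of $Y$ lies in $N$;
\item $G^-<ds$ on the closed $a$-neighbourhood of $X$;
\item $H_{1/2}(z)\subset H_1(z')$ whenever $z,z'\in N$ and $|z-z'|\leq a$.
\end{enumerate}
By (a2), a point of $X$ within distance $a$ of $J^+$ is within distance $a$ of $Y$. Let $C_2\geq1$ be a bound for $\|(D_zf)^{-1}\|$ on $N$, and set
\begin{equation}\label{eq:constants}
L:=4L_0+1,\qquad M:=\frac{4C_1C_2L}{a},\qquad\varepsilon:=\frac1{32M}.
\end{equation}
Note that $2L\varepsilon<a$.

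There are $\delta_0\in(0,a)$ and $t_0\in(0,1)$ such that
\begin{equation}\label{eq:escape}
\sup_{|\zeta|<\varepsilon}G^+(z+\zeta e_z)>t_0\qquad\text{for all }z\in X\text{ with }\dist(z,J^+)\leq\delta_0.
\end{equation}
Otherwise a sequence of such linear discs would converge to a disc in $K^+$, centred at a point $z\in Y$ and directed by $E^c_z$. This contradicts Corollary~\ref{cor:transverse}.

Let $\delta\in(0,\delta_0]$ be arbitrary, and define
\[
T:=\{z\in X:\dist(z,J^+)<\delta\},\qquad Q:=(X\cap K^+)\setminus T.
\]
Then $T\subset N$, and $Q$ is a compact subset of $\Int K^+$. If $z_j\in X$ and $0<G^+(z_j)\to0$, the limit points of $(z_j)$ lie in $J^+$. So we can fix $t\in(0,t_0]$ with $X\cap\{0<G^+\leq t\}\subset T$. For $n\geq0$, set
\[
P_n:=\bigcup_{j=0}^nf^j(Q),\qquad\rho_n(z):=\dist\bigl(z,P_n\cup\{G^+\geq t\}\bigr).
\]
Define $\rho_\infty$ in the same way with $P:=P(Q)$ in place of $P_n$. These functions are $1$-Lipschitz and non-increasing in $n$, and $\rho_\infty>0$ on $K^+\setminus P$. By \eqref{eq:escape}, $\rho_n\leq\varepsilon$ on $T$. Moreover,
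\begin{equation}\label{eq:trapped}
G^-(z)\leq s\ \text{ and }\ \rho_n(f^n(z))>0\quad\Longrightarrow\quad z,f(z),\dots,f^n(z)\in T,
\end{equation}
since each of these points satisfies $G^-\leq s$ and $G^+<t$, and lies outside $Q$.

\subsection{Construction of the branches}
Let $z\in T$ and $n\geq1$, with $y:=f^n(z)\in N$. An \emph{inverse branch of $f^n$ at $z$}, of radius $R$, is a holomorphic function $g$ on $D(0,R)$ with $g(0)=0$ and $|g|\leq a/2$, such that
\[
\psi(\zeta):=f^n\bigl(z+g(\zeta)e_z\bigr)
\]
is a horizontal graph at $y$ on which $G^+<t$. Such a function $g$ is injective, and
\begin{equation}\label{eq:green}
G^+\bigl(z+g(\zeta)e_z\bigr)<d^{-n}t\qquad(|\zeta|<R).
\end{equation}

\begin{proposition}\label{prop:derivative}
The following assertions hold for every $z\in\CC^2$ with $G^-(z)\leq s$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every $n\geq0$, we have $\|D_zf^n\|\geq M\rho_n(f^n(z))$.
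\item Let $n\geq1$ and $0<\rho<\rho_n(f^n(z))$. There is an inverse branch of $f^n$ at $z$, of radius $R\leq L\rho$, such that either $R=L\rho$, or the continuous extension of $\rho_n\circ\psi$ takes the value $\rho$ on the circle $\{|\zeta|=R\}$.
\end{enumerate}
In particular, if $n\geq1$ and $\rho_n(f^n(z))>0$, there is an inverse branch of radius $\rho_n(f^n(z))/4$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. For $n=0$, assertion (1) follows from \eqref{eq:trapped}, because $M\rho_0\leq M\varepsilon<1$ on $T$. Let $n\geq1$, and assume that (1) holds for $n-1$ at every point of $\{G^-\leq s\}$.

\emph{Step 1: assertion \textup{(2)} for $n$.} By \eqref{eq:trapped}, the points $z$ and $y:=f^n(z)$ lie in $T$, and $\rho<\varepsilon$. Set $u(\xi):=f^n(z+\xi e_z)$, and write $u(\xi)-y=F(\xi)e_y+v(\xi)$ with $v(\xi)\in E^s_y$. Consider the open neighbourhood of $0$
\[
W:=\bigl\{\xi\in D(0,a):\ \rho_n(u(\xi))>\rho,\ |u(\xi)-y|<a\bigr\}.
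\]
Let $\xi\in W$ and $z':=z+\xi e_z$. By (a1) and (a3), $z'\in N$ and $e_z\in H_1(z')$. By (a2), $G^-(z')<ds$, so that $G^-(f(z'))<s$. As $\rho_{n-1}(f^n(z'))>\rho$, both \eqref{eq:trapped} and the induction hypothesis apply to $f(z')$. Thus $z',\dots,f^n(z')\in N$, and
\[
C_2\|D_{z'}f^n\|\geq\|D_{f(z')}f^{n-1}\|\geq M\rho.
\]
By \eqref{eq:cone} and (a3), $u'(\xi)\in H_{1/2}(u(\xi))\subset H_1(y)$. With \eqref{eq:norm}, we obtain on $W$
\begin{equation}\label{eq:F}
|v'|\leq|F'|\qquad\text{and}\qquad|F'|\geq\frac{|u'|}2\geq\frac{M\rho}{2C_1C_2}=\frac{2L\rho}a.
\end{equation}

Let $R\leq L\rho$ be the largest radius such that the local inverse $g$ of $F$ at $0$ extends holomorphically to $D(0,R)$ with values in $W$. By \eqref{eq:F}, $|g'|\leq a/(2L\rho)$, and $\psi=u\circ g$ is a horizontal graph at $y$. Hence $g$ and $\psi$ extend continuously to the closed disc, where $|g|\leq a/2$ and $|\psi-y|\leq2L\varepsilon<a$. As $\rho_n\circ\psi\geq\rho$, we have $G^+\circ\psi<t$. So $g$ is an inverse branch.

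Suppose that $R<L\rho$ and that $\rho_n\circ\psi>\rho$ on the circle $\{|\zeta|=R\}$. Then $g$ maps the closed disc into $W$, where $F$ is locally biholomorphic. Therefore $g$ extends across the circle with values in $W$, against the choice of $R$. This proves (2).

\emph{Step 2: assertion \textup{(1)} for $n$.} We may assume that $\rho_n(y)>0$. Apply (2) with $\rho:=\rho_n(y)/2$. As $\rho_n\circ\psi$ is $2$-Lipschitz, both alternatives give $R\geq\rho_n(y)/4$, which is the last assertion of the proposition. By \eqref{eq:escape} and \eqref{eq:green}, the univalent function $g$ omits a value of modulus less than $\varepsilon$. Koebe's quarter theorem gives $R|g'(0)|\leq4\varepsilon$. Since $u'(0)\in H_{1/2}(y)$,
\begin{equation}\label{eq:koebe}
\|D_zf^n\|\geq\frac{|F'(0)|}2=\frac1{2|g'(0)|}\geq\frac{\rho_n(y)}{32\varepsilon}=M\rho_n(y).
\end{equation}
This completes the induction.
\end{proof}

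\subsection{Limits of the branches}

\begin{lemma}\label{lem:limits}
Let $n_j\to\infty$, and let $g_j$ be an inverse branch of $f^{n_j}$ at $z_j\in T$, of radius $R_j$. Set $h_j(\xi):=z_j+g_j(R_j\xi)e_{z_j}$ for $\xi\in\DD$. Assume that $\dist(h_j(\xi_j),J^+)\to0$ for some points $\xi_j$ of a compact subset of $\DD$. Then $h_j'\to0$ locally uniformly on $\DD$.
\end{lemma}

\begin{proof}
The maps $h_j$ are uniformly bounded, so it suffices to show that every limit $h$ is constant. We may assume that $z_j\to z\in X\cap N$ and $\xi_j\to\xi\in\DD$. The map $h$ takes values in the line $z+E^c_z$, within distance $a/2$ of $z$. By \eqref{eq:green}, it takes values in $K^+$. By (a2) and (a3), the point $x:=h(\xi)$ lies in $Y$, and $E^c_z\subset H_1(x)$. If $h$ were not constant, its image would contain a neighbourhood of $x$ in that line. This contradicts Corollary~\ref{cor:transverse}.
\end{proof}

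\begin{corollary}\label{cor:expansion}
Let $n_j\to\infty$, and let $z_j$ be points with $G^-(z_j)\leq s$ and $\dist(z_j,J^+)\to0$. If $\inf_j\rho_\infty(f^{n_j}(z_j))>0$, then $\|D_{z_j}f^{n_j}\|\to\infty$.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:derivative} gives inverse branches $g_j$ at $z_j$ of a fixed radius. By Lemma~\ref{lem:limits} with $\xi_j=0$, we have $g_j'(0)\to0$. As in \eqref{eq:koebe}, $\|D_{z_j}f^{n_j}\|\geq1/(2|g_j'(0)|)$.
\end{proof}

\section{Rotation domains: proof of Theorem A}\label{sec:rotation}

We take $Q$ and $P=P(Q)$ as in Section~\ref{ssec:Q}, with $\delta=\delta_0$.

\begin{proof}[Proof of Theorem A]
(1) Let $q\notin P$ be a periodic point of period $m$. Proposition~\ref{prop:derivative}(1) gives $\|D_qf^{mn}\|\geq M\rho_\infty(q)>0$ for every $n$, so $q$ is not a sink.

Let $x_j$ be points of a compact subset of $J\setminus P$, and let $n_j\to\infty$. Corollary~\ref{cor:expansion} applies to $z_j:=f^{-n_j}(x_j)\in J$. By \eqref{eq:norm}, $\|D_{z_j}f^{n_j}|_{E^c}\|\to\infty$, that is, $\|D_{x_j}f^{-n_j}|_{E^c}\|\to0$.

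(2) Let $\Sigma$, $\Omega$, $\varphi$, $\lambda$ and $m$ be as in Theorem~\ref{thm:recurrent}. The set $\Sigma$ is a union of compact $f^m$-invariant circles, so $\Sigma\subset K^+\cap K^-$. As it is closed in $\Omega$, we have $\overline\Sigma\setminus\Sigma\subset J^+\cap K^-=J$.

Suppose that a point $x\in\overline\Sigma\setminus\Sigma$ lies outside $P$. Choose $x_j=\varphi(\zeta_j)\to x$ with $\rho_\infty(x_j)\geq\rho_\infty(x)/2$. Fix $j$. By \eqref{eq:trapped}, the backward orbit of $x_j$ lies in $N$. The nonzero vectors
\[
w_n:=D_{x_j}f^{-n}\bigl(\varphi'(\zeta_j)\bigr),\qquad n\geq0,
\]
are bounded, because $w_{mk}=\lambda^{-k}\varphi'(\lambda^{-k}\zeta_j)$. If $w_n\notin H_{1/2}$ for some $n$, then $w_{n+1}\notin H_{1/2}$ by \eqref{eq:cone}, and $|w_{n+1}|\geq2|w_n|$ by \eqref{eq:vertical}. By induction the sequence would be unbounded. Hence every $w_n$ lies in the cone $H_{1/2}$ at its base point.

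Choose $k\geq j$ with $\lambda^{-k}$ so close to $1$ that $n_j:=mk$ and $z_j:=f^{-n_j}(x_j)$ satisfy $|z_j-x_j|\leq1/j$ and $|w_{n_j}|\geq|w_0|/2$. By \eqref{eq:norm},
\[
\|D_{z_j}f^{n_j}\|\leq C_1\frac{|w_0|}{|w_{n_j}|}\leq2C_1.
\]
As $z_j\to x\in J^+$, this contradicts Corollary~\ref{cor:expansion}.
\end{proof}

\section{Finiteness: proof of Theorem B}\label{sec:finite}

\subsection{Periodic components}
We use twice the elementary fact that a bounded orbit with finitely many accumulation points converges to a cycle.

\begin{lemma}\label{lem:nonrecurrent}
Let $\Omega$ be a component of period $m$ which is not recurrent. Then $f^{mn}$ converges locally uniformly on $\Omega$ to a semi-parabolic point of $J$.
\end{lemma}

\begin{proof}
Let $h$ be the limit on $\Omega$ of a subsequence of $(f^{mn})$. It takes values in $\partial\Omega\cap K^-\subset J$. Suppose that $D_zh\neq0$ at some $z\in\Omega$. The orbit of $z$ accumulates only on $J$, so $f^i(z)\in\Lambda$ for some $i$. As cones have nonempty interior, there is a vector $w$ with $D_zh(w)\neq0$ and $D_zf^i(w)\in H_1(f^i(z))$. By \eqref{eq:cone}, $D_zh(w)\in H_{1/2}(h(z))$. The disc $\zeta\mapsto h(z+\zeta w)$ then contradicts Corollary~\ref{cor:transverse}.

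So every limit $h$ is constant. Its value is fixed by $f^m$, since $f^m\circ h=h\circ f^m$. By (H3) there are finitely many such values, hence only one, say $q\in J$. The multiplier of $q$ along $E^s$ has modulus less than one. The point $q$ is not a sink, as it lies in $J^+$. It is not a saddle, as it attracts an open set. By Theorem~\ref{thm:local}(1), it is semi-parabolic.
\end{proof}

\begin{corollary}\label{cor:periodic}
Let $Q'$ be a compact subset of the union of the periodic components. Then $P(Q')$ lies in the closure of a finite union of periodic components, and $P(Q')\cap J^+$ is a finite set of semi-parabolic points.
\end{corollary}

\begin{proof}
The set $Q'$ meets finitely many components, each in a compact set. By Theorem~\ref{thm:recurrent} and equicontinuity, the forward orbit of a compact subset of a recurrent component is relatively compact in $\Int K^+$. Lemma~\ref{lem:nonrecurrent} applies to the other components.
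\end{proof}

\subsection{Wandering components}

\begin{proof}[Proof of Theorem B]
By Corollary~\ref{cor:periodic}, it suffices to exclude wandering components. Suppose that there is one. Choose a point $c_*$ in it which lies on none of the countably many strong stable curves of semi-parabolic points. Replacing $c_*$ by a forward iterate, we may assume that $G^-(c_*)\leq s$. We apply Section~\ref{sec:bib} with $\delta$ so small that $c_*\in Q$.

Write $Q=Q^w\sqcup Q^p$, where the compact sets $Q^w$ and $Q^p$ lie in the wandering and in the periodic components. As $Q$ meets finitely many components, there is $k\geq1$ such that
\begin{equation}\label{eq:k}
f^j(\Omega)\cap Q=\emptyset\qquad\text{for every }j\geq k\text{ and every component }\Omega\text{ which meets }Q^w.
\end{equation}

\emph{Step 1: times of closest approach.} Set $\omega(z):=\min\{1,\dist(z,P(Q^p))\}$, with $\omega\equiv1$ if $Q^p$ is empty. This function is $1$-Lipschitz, and it is positive on the wandering components by Corollary~\ref{cor:periodic}. On these components, define
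\[
\kappa(z):=\frac{\dist(z,J^+)}{\omega(z)},\qquad\text{and set}\qquad\kappa_n:=\min_{f^n(Q^w)}\kappa>0.
\]
The orbit of $c_*$ visits each component at most once, so its accumulation points lie in $J^+$. They do not all lie in $P(Q^p)$. Otherwise, by Corollary~\ref{cor:periodic}, the orbit would converge to a semi-parabolic cycle. By Theorem~\ref{thm:local}(2) it would enter a petal, and a petal lies in a periodic component. It follows that $\inf_n\kappa_n=0$.

There are therefore infinitely many $n$ with
\begin{equation}\label{eq:record}
\kappa_n\leq\kappa_m\qquad\text{for }0\leq m\leq n,
\end{equation}
and $\kappa_n\to0$ along them. Let $n>k$ be a large integer of this kind. Choose $c\in Q^w$ such that $y:=f^n(c)$ satisfies $\kappa(y)=\kappa_n$. Let $U$ be the component of $y$, and set
\[
r:=\dist(y,J^+)=\kappa_n\,\omega(y)\leq\kappa_n.
\]

\emph{Step 2: the earlier post-critical points stay away from $U$.} We claim that, for $n$ large,
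\begin{equation}\label{eq:free}
\rho_{n-k}(w)\geq r/2\qquad\text{for every }w\in\overline U\text{ with }|w-y|\leq2L_0r.
\end{equation}
Let $|w'-w|<r/2$, so that $|w'-y|\leq(2L_0+1)r$. The point $y$ lies in the compact set $X\cap K^+$ and $r\to0$, so $G^+(w')<t$ for $n$ large. Next,
\[
\omega(w')\geq\bigl(1-(2L_0+1)\kappa_n\bigr)\,\omega(y)\geq\omega(y)/2
\]
for $n$ large. In particular $w'\notin P(Q^p)$. Finally, suppose that $w'\in f^m(Q^w)$ with $m\leq n-k$. By \eqref{eq:k}, $w'$ lies in a component other than $U$. As $w\in\overline U$, the segment $[w',w]$ meets $J^+$. Hence
\[
\kappa_m\leq\kappa(w')<\frac{r/2}{\omega(y)/2}=\kappa_n,
\]
which contradicts \eqref{eq:record}. So $w'\notin P_{n-k}\cup\{G^+\geq t\}$, and \eqref{eq:free} is proved.

\emph{Step 3: an inverse branch which crosses $J^+$.} By \eqref{eq:free} with $w=y$, Proposition~\ref{prop:derivative}(2) applies to the point $z:=f^k(c)$, the iterate $f^{n-k}$ and $\rho:=r/4$. It gives an inverse branch $g$ of some radius $R$, and a horizontal graph $\psi$ at $y$. Let $R'\leq R$ be the largest radius with $\psi(D(0,R'))\subset U$.

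For $n$ large, a point $x\in J^+$ nearest to $y$ lies in $Y$, and $r\leq r_0$. By Corollary~\ref{cor:transverse}, $\gamma_x(\DD)\subset J^+$, so Lemma~\ref{lem:crossing} gives $R'\leq L_0r$. By \eqref{eq:free}, $\rho_{n-k}\circ\psi\geq r/2$ on the closed disc of radius $R'$. This function is $2$-Lipschitz, so it can take the value $r/4$ only where $|\zeta|\geq R'+r/8$. Moreover $L\rho=(L_0+\frac14)r\geq R'+r/8$. In both alternatives of Proposition~\ref{prop:derivative}(2), we thus have
\[
R\geq R'+r/8,\qquad\text{and hence}\qquad\frac{R'}R\leq\frac{8L_0}{8L_0+1}<1.
\]
By the maximality of $R'$, there is $\zeta$ with $|\zeta|=R'$ and $\psi(\zeta)\in\partial U\subset J^+$.

\emph{Step 4: conclusion.} Set $h_n(\xi):=z+g(R\xi)e_z$ and $\xi_n:=\zeta/R$. The points $\xi_n$ stay in a compact subset of $\DD$, and $h_n(\xi_n)\in J^+$ by the invariance of $J^+$. Lemma~\ref{lem:limits} gives $|h_n(\xi_n)-h_n(0)|\to0$ as $n\to\infty$ along \eqref{eq:record}. But $h_n(0)$ lies in the fixed compact set $f^k(Q)$, which is disjoint from $J^+$. This is a contradiction.
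\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $Q$ and $P$ be as in Section~\ref{sec:rotation}. By Theorem~B and Corollary~\ref{cor:periodic}, the set $P$ meets finitely many components, and $\Pi:=P\cap J^+$ is a finite set of semi-parabolic points.

\begin{proposition}\label{prop:no-rotation}
The map $f$ has no rotation domain.
\end{proposition}

\begin{proof}
Let $\varphi\colon\mathcal A\to\Omega$ parametrize a rotation domain, and let $S$ be a polynomial on $\CC^2$ which vanishes on $\Pi$. The map $\varphi$ is bounded, and proper into $\Omega$. By Theorem~A(2), its cluster values as $|\zeta|\to1$ lie in $\Pi$, so $S\circ\varphi(\zeta)\to0$ uniformly as $|\zeta|\to1$. All Laurent coefficients of $S\circ\varphi$ therefore vanish. As $S$ is arbitrary, $\varphi(\mathcal A)\subset\Pi$, which is absurd.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(2) By Theorem~A(1), $\|D_xf^{-n}|_{E^c}\|\to0$ uniformly on compact subsets of $J\setminus\Pi$. In particular, every periodic point of $J\setminus\Pi$ is a saddle.

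(1) Every component is periodic, by Theorem~B. A recurrent component is the basin of a sink, by Theorem~\ref{thm:recurrent} and Proposition~\ref{prop:no-rotation}. The sinks lie in $P$, so there are finitely many such components. Any other component converges to a semi-parabolic cycle in $J$, by Lemma~\ref{lem:nonrecurrent}, and by Theorem~\ref{thm:local}(2) one of its images contains a petal. By (2) there are finitely many petals, hence finitely many such components.

(3) Fix a saddle $p$, and let $x\in J\setminus\Pi$. By (H3), there are points $x_j\in W^s(p)\cap Y$ and $y_j\in W^u(p)$ which tend to $x$. We may assume that $\rho_\infty(y_j)\geq4R$, where $R:=\rho_\infty(x)/8$.

Fix $j$. For each $n\geq1$, Proposition~\ref{prop:derivative} gives an inverse branch of $f^n$ at $f^{-n}(y_j)$, of radius $R$. By (a2), the corresponding horizontal graph at $y_j$ lies in $\{G^-\leq d^{1-n}s\}$. A limit of these graphs as $n\to\infty$ is a horizontal graph $\psi_j$ of radius $R$ at $y_j$, contained in $K^-$. By Lemma~\ref{lem:vitali}, $\psi_j$ is a disc in $W^u(p)$, and $\gamma_{x_j}$ is a disc in $W^s(p)$. By Lemma~\ref{lem:crossing}, for large $j$ they meet transversally, at points which tend to $x$. Transverse homoclinic points are limits of saddles, by the Birkhoff--Smale theorem. Hence $x\in J^*$.

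As $\Pi$ is finite, it remains to show that no point $q\in J$ is isolated in $J$. The function $G^-\circ\gamma_q$ is continuous and nonnegative, vanishes at $0$, and is harmonic where it is positive. If its zero at $0$ were isolated, it would be harmonic near $0$ by the removable singularity theorem, against the minimum principle. So $q$ is a limit of other points of $\gamma_q(\DD)\cap K^-$. These lie in $J$, by Corollary~\ref{cor:transverse} and (H2).
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:hyperbolic}]
The two conditions are clearly necessary. Assume that they hold. If $|b|=1$, the product $\|Df^n|_{E^s}\|\,\|Df^n|_{E^c}\|$ is bounded above and below, so domination already gives hyperbolicity. Otherwise, replacing $f$ by $f^{-1}$ if necessary, we may assume that $f$ is dissipative. Then $E^s$ is uniformly contracted. Part (2) of the Main Theorem, applied to the compact set $J$, shows that $E^c$ is uniformly expanded.
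\end{proof}

\begin{corollary}
Let $f$ be as in the Main Theorem, and let $\nu$ be an ergodic invariant probability measure on $J$ which is not carried by a semi-parabolic cycle. Then $\nu$ has one negative and one positive Lyapunov exponent.
\end{corollary}

\begin{proof}
The exponent along $E^s$ is negative. Choose a compact set $Z\subset J$ without semi-parabolic points, with $\nu(Z)>0$. There is $n_0$ such that $\|D_xf^{-n}|_{E^c}\|\leq1/2$ for $x\in Z$ and $n\geq n_0$. Cut a typical backward orbit at every $n_0$-th visit to $Z$. Birkhoff's theorem then shows that the exponent along $E^c$ is at least $\nu(Z)(\log2)/n_0$.
\end{proof}

In Theorem~C, the hypothesis means that near each point of $J$, in suitable holomorphic coordinates, $J^+$ is the union of a continuous family of disjoint holomorphic graphs, its \emph{plaques}. The reduction to a dominated splitting is in the spirit of \cite{BD22}, and we do not claim it as new.

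\begin{proof}[Proof of Theorem C]
For $x\in J$, let $E_x$ be the tangent line of the plaque through $x$. It depends continuously on $x$. By Lemma~\ref{lem:family}, applied locally to the plaques, every smooth holomorphic disc in $K^+$ through $x$ is tangent to $E_x$. In particular, the line field $E$ is invariant.

Let $\nu$ be an ergodic invariant measure on $J$, with exponents $\chi_1\leq\chi_2$. Their sum is $\log|b|<0$. The local Pesin stable manifold of a typical point $x$ is a complex manifold contained in $K^+$. It is not open, as $x\in J^+$. So $\chi_2\geq0$, and this manifold is a disc, tangent to $E_x$. Thus $E$ carries the exponent $\chi_1$, and the quotient bundle $\CC^2/E$ carries $\chi_2$. The continuous function
\[
\log\|Df|_E\|-\log\|Df|_{\CC^2/E}\|
\]
has integral $\chi_1-\chi_2\leq\log|b|$ for every such $\nu$. Its Birkhoff sums on $J$ are therefore at most $C-cn$, for some constants $C,c>0$.

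The continuous line fields on $J$ transverse to $E$ are the graphs of the continuous sections of $\operatorname{Hom}(E^\perp,E)$. The differential of $f$ acts affinely on this Banach space, and by the above estimate some iterate of this action is a contraction. Its fixed point is an invariant line field $E^c$, and $E\oplus E^c$ is a dominated splitting. The Main Theorem and Corollary~\ref{cor:hyperbolic} now apply.
\end{proof}

\section{Questions}\label{sec:questions}

\begin{question}
Does the Main Theorem hold if the dominated splitting is only given on $J^*$?
\end{question}

For a hyperbolic splitting, the answer is positive by \cite{Duj20}. Our proof needs the splitting on all of $J$ in order to have $Q\subset\Int K^+$.

\begin{question}
Is every H\'enon map with a dominated splitting on $J$ a limit of hyperbolic H\'enon maps of the same degree?
\end{question}

\end{document}
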